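\documentclass[notitlepage,11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\Db{\overline{\mathcal{D}}}
\def\tP{\widetilde P}
\def\tQ{\widetilde Q}
\def\eps{\varepsilon}
\def\proof{\noindent{\textbf{Proof. }}}
\def\QED{\hfill {$\square$}\goodbreak \medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Sharp weighted Sobolev inequalities for the\\ Cauchy-Riemann operator and for the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize We compute the best constant in the critical Sobolev inequality for the
Cauchy-Riemann operator, for every $1<p<2$ and every power weight. This gives the exact
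norm of the Cauchy transform from $L^p$ to $L^{2p/(2-p)}$. The proof rests on a complete
integration of the Euler-Lagrange system. Then we discuss when the best constant in the
second order Sobolev inequality for the gradient is the radial one.
\end{abstract}

\section{Introduction}

This paper originates from the dilation invariant inequality
\begin{equation}
\label{eq:second}
\int_{\R^n}|x|^{\alpha}|\Delta u|^p\,dx\ge S(\alpha)
\left(\int_{\R^n}|x|^{\frac{\alpha q}{p}}|\nabla u|^q\,dx\right)^{p/q}
\quad\forall\, u\in C^2_c(\R^n\!\setminus\!\{0\}),
\end{equation}
where $n\ge2$, $1<p<n$, $\alpha\in\R$, $q=\frac{np}{n-p}$ and $u$ is real valued.
We let $S(\alpha)$ be the best constant, and $S_{\rm r}(\alpha)$ the best constant
among radial functions.

Musina \cite[Theorem 1.5]{Mu} determined $S_{\rm r}(\alpha)$ and its extremals. For
$\alpha=0$ they are generated by the function $U$ with
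\begin{equation}
\label{eq:U}
\nabla U(x)=-x\,(1+|x|^q)^{-n/q}.
\end{equation}
She also pointed out that best constants in the non radial setting were unknown, for general
parameters, already in the case of Rellich inequalities. For those we refer to \cite{CM} if
$p=2$ and to \cite{MSS} if $p\neq2$.

For the first order inequalities of Caffarelli, Kohn and Nirenberg, the region where the
radial constant is sharp was found by Dolbeault, Esteban and Loss \cite{DEL} if $p=2$, and
recently by Fan, Li and Zhang \cite{FLZ} for general $p$. Much less is known about
(\ref{eq:second}). Talenti's comparison theorem \cite{Ta2} gives $S(0)=S_{\rm r}(0)$ if
$q\le2$, that is, if $p\le\frac{2n}{n+2}$. It gives no information for $q>2$, and
in particular none in the plane.

For $n=2$ we identify $\R^2$ with $\C$ and we put $D=\partial_1+i\partial_2=2\partial_{\bar x}$.
If $\psi=\partial_1u-i\partial_2u$, then $|\psi|=|\nabla u|$ and $D\psi=\Delta u$. Thus
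(\ref{eq:second}) is a special case of
\begin{equation}
\label{eq:first}
\int_{\C}|x|^{\alpha}|D\psi|^p\,dx\ge K(\alpha)
\left(\int_{\C}|x|^{\frac{\alpha q}{p}}|\psi|^q\,dx\right)^{p/q}
\quad\forall\, \psi\in C^1_c(\C\!\setminus\!\{0\},\C).
\end{equation}
Our main result gives the best constant $K(\alpha)$ for all values of the parameters. We put
$a=\frac{p}{p-1}$ and
\begin{equation}
\label{eq:constants}
\begin{gathered}
h=2-\frac{2+\alpha}{p}~,\qquad d={\rm dist}(h,\Z)~,\qquad d_*=\min\Big\{\frac2a,\frac2q\Big\},\\
\kappa=\frac{8\pi^2}{a^{2/q}\,q^{2/a}\,\sin(2\pi/q)}~.
\end{gathered}
\end{equation}
If $d>0$, then (\ref{eq:first}) extends to all functions on $\C\setminus\{0\}$ for which both
integrals are finite, see Lemma \ref{L:linear}. Extremals are understood in this class.

\begin{Theorem}
\label{T:main}
Let $1<p<2$ and $\alpha\in\R$. Then
$$
K(\alpha)=\big(\kappa\,\min\{d,d_*\}\big)^{p/2}.
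$$
If $d>0$, then $K(\alpha)$ is achieved if and only if $d\le d_*$. If $0<d<d_*$, let $j$ be the
integer nearest to $h$ and let $\ell=h-j$. Then the extremals are the functions
\begin{equation}
\label{eq:extremals}
\psi(x)=c\,x^{j-1}|x|^{a\ell}\big(1+\mu|x|^{(a+q)\ell}\big)^{-2/q},\qquad c\in\C\setminus\{0\},~\mu>0.
\end{equation}
\end{Theorem}

The case $\alpha=0$ lies exactly at the threshold $d=d_*$. It can be stated in terms of the
Cauchy transform $\mathcal Cf(x)=\frac1\pi\int_\C\frac{f(y)}{x-y}\,dy$.

\begin{Theorem}
\label{T:Cauchy}
Let $1<p<2$. The norm of $\mathcal C:L^p(\C)\to L^q(\C)$ equals $2(\kappa d_*)^{-1/2}$.
Equivalently, the inequality $\|D\psi\|_p\ge(\kappa d_*)^{1/2}\|\psi\|_q$ holds with a sharp
constant. Its extremals are
\begin{align*}
\psi&=c\,\overline{(x-x_0)}\,\big(1+\mu|x-x_0|^q\big)^{-2/q}&&\textit{if $p<4/3$,}\\
\psi&=\overline{B}\,\big(|A|^4+|B|^4\big)^{-1/2}&&\textit{if $p=4/3$,}\\
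\psi&=c\,\big(1+\mu|x-x_0|^{a}\big)^{-2/q}&&\textit{if $p>4/3$,}
\end{align*}
where $c\neq0$, $\mu>0$, $x_0\in\C$, and $A,B$ are linearly independent complex polynomials in
$x$ of degree at most one.
\end{Theorem}

We have not found this norm in the literature for any $p$. For $p\ge4/3$ the constant is
the one of Aubin \cite{Au} and Talenti \cite{Ta}. Hence their inequality survives, for complex
functions, when the gradient is replaced by $2\partial_{\bar x}$. For $p=4/3$ the norm is
$2/\pi$. Taking the modulus of the kernel and using Lieb's theorem \cite{Lie} only gives the
bound $2/\sqrt\pi$.

Theorem \ref{T:Cauchy} also yields the sharp Sobolev inequality for the planar Dirac
operator, see Remark \ref{R:Dirac}. The corresponding problem in dimension three was raised by
Frank and Loss \cite{FL}, and Wang and Zhang \cite{WZ} showed that Killing spinors are not
extremals.

Now we return to (\ref{eq:second}).

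\begin{Theorem}
\label{T:plane}
Let $n=2$, $1<p<2$ and $\alpha\neq2(p-1)$. Then $S_{\rm r}(\alpha)=(\kappa|h|)^{p/2}$, and the
following facts hold.
\begin{description}
\item$i)$ If $|\alpha-2(p-1)|\le\min\{2(p-1),2-p\}$, then $S(\alpha)=S_{\rm r}(\alpha)$. If the
inequality on $\alpha$ is strict, then every extremal is radial.
\item$ii)$ If $p\le4/3$, then $S(\alpha)=S_{\rm r}(\alpha)$ if and only if $0\le\alpha\le4(p-1)$.
For $\alpha=0$ the extremals are obtained from $U$ by translations, dilations, multiplication
by a real constant and addition of a constant.
\end{description}
\end{Theorem}

Some restriction on $p$ is needed in the unweighted case, in every dimension.

\begin{Theorem}
\label{T:breaking}
Let $n\ge2$ and $\frac{3n}{n+2}<p<n$. Then $S(0)<S_{\rm r}(0)$.
\end{Theorem}

For instance, the radial constant is not sharp for $n=3$, $p=2$. We do not decide whether
$S(0)=S_{\rm r}(0)$ for $n=2$ and $\frac43<p\le\frac32$, nor for $n\ge3$ and
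$\frac{2n}{n+2}<p\le\frac{3n}{n+2}$. Subcritical exponents $q$ are not treated here.

\bigskip

The Cauchy kernel is not positive, so rearrangements are not available. We solve the
Euler-Lagrange system instead. In Section \ref{S:EF} we move it to a cylinder by an
Emden-Fowler transform. In Section \ref{S:system} we show that for every $p$ it has a
holomorphic quadratic differential, which must vanish. It follows that all finite energy
solutions, minimizing or not, are generated by two rational functions, and that their energy is
a sum of residues (Theorem \ref{T:class}). Theorems \ref{T:main} and \ref{T:Cauchy} are deduced
in Section \ref{S:first}. Theorems \ref{T:plane} and \ref{T:breaking} are proved in Section
\ref{S:second}.

The use of a holomorphic quadratic differential goes back to Hopf. For $p=4/3$, related
differentials appear in the spinor representation of surfaces \cite{Fr}, \cite{Am}. Our
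representation formula plays the role that Liouville's formula has for $-\Delta u=e^u$,
compare with \cite{CW}.

\bigskip

\small
\noindent
{\bf Notation.} The letters $c,C$ denote constants, $\|\cdot\|_r$ is the norm in $L^r$, and
$r'=\frac r{r-1}$. Except in Section \ref{SS:breaking} we have $n=2$. Then $a,q>2$ and
$$
\frac1a+\frac1q=\frac12~,\qquad aq=2(a+q)~,\qquad \frac a2-1=\frac aq~,\qquad\frac q2-1=\frac qa~.
$$
In particular $d_*={\rm dist}(2/a,\Z)={\rm dist}(2/q,\Z)$.

We let $Z=\R\times(\R/2\pi\Z)$, with coordinate $\zeta=s+i\theta$ and measure $ds\,d\theta$. We
identify $Z$ with $\C\setminus\{0\}$ through $x=e^\zeta$, and we put
$\D=\partial_s+i\partial_\theta=\bar xD$ and $\Db=\partial_s-i\partial_\theta$.
\normalsize

\section{The Emden-Fowler transform}
\label{S:EF}

To a function $\psi$ on $\C\setminus\{0\}$ we associate the function $g$ on $Z$ defined by
\begin{equation}
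\label{eq:EF}
\psi(x)=x^{-1}|x|^h\,g(\zeta).
\end{equation}
Then $D\psi=|x|^{h-2}(\D+h)g$, and the two integrals in (\ref{eq:first}) become
$\|(\D+h)g\|_p^p$ and $\|g\|_q^q$. Therefore
$$
K(\alpha)=E(h)^{p/2},\qquad
E(h):=\inf_{\scriptstyle g\in W^{1,p}(Z)\atop\scriptstyle g\ne0}\frac{\|(\D+h)g\|_p^2}{\|g\|_q^2}~.
$$
Multiplication by $e^{i\theta}$ shows that $E$ has period $1$. Testing with $g(\eps s)$, where
$\eps\to0$, gives $E(0)=0$. From now on we assume $h\notin\Z$.

\begin{Lemma}
\label{L:linear}
For any $r\in(1,\infty)$ the operator $\D+h:W^{1,r}(Z)\to L^r(Z)$ is an isomorphism. Its inverse
$T$ is the convolution with a kernel bounded by $C\varrho^{-1}e^{-c\varrho}$, where
$\varrho={\rm dist}(\zeta,0)$ and $c>0$. If $g\in L^t(Z)$ for some $t\in(1,\infty)$ and
$(\D+h)g=f\in L^r(Z)$, then $g=Tf$. The same facts hold for $-\D+h$, whose inverse is the
transpose $T^t$.
\end{Lemma}

\proof
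We can assume $0<h<1$. The function $\frac1{2\pi}e^{-hs}(1-e^{-\zeta})^{-1}$ is a fundamental
solution and satisfies the stated bound. Hence $T$ is bounded on $L^r$. Summing the local
Calder\'on-Zygmund estimates over strips of unit length, we see that $T$ maps $L^r$ into
$W^{1,r}$. Finally, the Fourier coefficients of a solution to $(\D+h)g=0$ are multiples of
$e^{(l-h)s}$, $l\in\Z$. They vanish if $g\in L^t+L^r$.
\QED

By the Sobolev embedding, $T$ maps $L^p$ into $L^q$, and its norm is $E(h)^{-1/2}$. This is also
the norm of $T^t:L^{q'}\to L^a$.

We shall study the Hamiltonian system
\begin{equation}
\label{eq:system}
\begin{cases}
(\D+h)g=|k|^{a-2}\,\bar k\\
(-\D+h)k=|g|^{q-2}\,\bar g.
\end{cases}
\end{equation}
By a {\em solution} we mean a pair $(g,k)\in L^q(Z)\times L^a(Z)$, different from $(0,0)$, that
satisfies (\ref{eq:system}) in the sense of distributions. Its {\em energy} is
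$\mathcal E=\|k\|_a^a$.

\begin{Lemma}
\label{L:EL}
Every solution has energy $\mathcal E\ge E(h)$. The minimizers for $E(h)$ are the nonzero
multiples of the first components of the solutions with $\mathcal E=E(h)$.
\end{Lemma}

\proof
Put $f=|k|^{a-2}\bar k$. From $g=Tf$ and $k=T^t(|g|^{q-2}\bar g)$ we get
$\|g\|_q^q=\int kf=\|f\|_p^p=\mathcal E$. Thus the quotient at $g$ equals
$\mathcal E^{2/p-2/q}=\mathcal E$. Conversely, let $g$ be a minimizer and $f=(\D+h)g$. Normalize $g$
so that $\|f\|_p^p=\|g\|_q^q$. Its Euler-Lagrange equation is (\ref{eq:system}), with
$k=|f|^{p-2}\bar f$.
\QED

\section{Integration of the Hamiltonian system}
\label{S:system}

Let $P,Q$ be meromorphic functions of $x\in\C\setminus\{0\}$ such that
\begin{equation}
\label{eq:W}
x\,(qPQ'-aQP')+(a+q)h\,PQ=\frac12~.
\end{equation}
We associate to them the functions
\begin{equation}
\label{eq:rep}
\begin{gathered}
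N=\big(q|x|^{-ah}|P|^a+a|x|^{qh}|Q|^q\big)^{-1},\\
g=|x|^h\,\overline Q\,N^{2/q},\qquad k=|x|^{-h}\,\overline P\,N^{2/a},
\end{gathered}
\end{equation}
and the differential
\begin{equation}
\label{eq:omega}
\omega=\frac{dx}{2xPQ}=q\,\frac{dQ}{Q}-a\,\frac{dP}{P}+(a+q)h\,\frac{dx}{x}~.
\end{equation}
If $P,Q$ are rational, then $\omega$ has only simple poles on the Riemann sphere, with real
residues. We call {\em weight} of a pole its residue divided by $a+q$.

\begin{Theorem}
\label{T:class}
The solutions to (\ref{eq:system}) are exactly the pairs (\ref{eq:rep}), where $P,Q$ are
rational functions satisfying (\ref{eq:W}). The energy equals $\kappa$ times the sum of the
positive weights of $\omega$.
\end{Theorem}

\subsection{A conservation law}

It is convenient to work on the universal cover $\C$ of $Z$, with the functions
$$
v=e^{-ih\theta}g~,\qquad w=e^{ih\theta}k~,\qquad F=|w|^{a-2}\bar w~,\qquad G=|v|^{q-2}\bar v~.
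$$
System (\ref{eq:system}) becomes
\begin{equation}
\label{eq:lift}
\D v=F~,\qquad \D w=-G~.
\end{equation}
Solutions are of class $C^2$ by Lemma \ref{L:regularity} in the Appendix.

\begin{Lemma}
\label{L:Hopf}
For any solution, the function $\mathcal H=q\,w\,\Db v-a\,v\,\Db w$ vanishes identically.
\end{Lemma}

\proof
From (\ref{eq:lift}) we get
\begin{equation}
\label{eq:moduli}
\Db|w|^a=\frac a2\big(F\,\Db w-\overline{FG}\big),\qquad
\Db|v|^q=\frac q2\big(G\,\Db v+\overline{FG}\big).
\end{equation}
Since $wF=|w|^a$ and $vG=|v|^q$, it follows that
$$
w\,\Db F=\frac aq\,F\,\Db w-\frac a2\,\overline{FG}~,\qquad
v\,\Db G=\frac qa\,G\,\Db v+\frac q2\,\overline{FG}~.
$$
Here we used that $q$ is the critical exponent. Therefore
$$
\D\mathcal H=-qG\,\Db v+qw\,\Db F-aF\,\Db w+av\,\Db G=0,
$$
so that $\mathcal H$ is holomorphic. It is periodic in $\theta$. It belongs to $L^1(Z)$, because
$k\in L^a$, $g\in W^{1,p}$ and $g\in L^q$, $k\in W^{1,q'}$. Its Fourier coefficients are
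integrable multiples of $e^{ls}$, hence they vanish.
\QED

We shall use Carleman's similarity principle \cite[Theorem 2.3.5]{MS} in the following form. If a
$C^1$ map $W:\C\to\C^2$ satisfies $|\D W|\le C|W|$ locally, then near each point $W$ is the product
of a continuous invertible matrix and a holomorphic vector. In particular, unless $W\equiv0$, its
zeros are isolated and have finite order.

\begin{Lemma}
\label{L:mero}
Any solution has the form (\ref{eq:rep}), with $P,Q$ meromorphic on $\C\setminus\{0\}$ and
satisfying (\ref{eq:W}). Conversely, any such $P,Q$ produce a distributional solution of the
equations in (\ref{eq:system}).
\end{Lemma}

\proof
Given a solution, put
$$
N=q|w|^a+a|v|^q,\qquad \tP=\bar w\,N^{-2/a},\qquad\tQ=\bar v\,N^{-2/q}.
$$
By (\ref{eq:moduli}) we have $\Db N=\frac{aq}2(F\,\Db w+G\,\Db v)$. Hence, where $N>0$,
$$
\Db\big(wN^{-2/a}\big)=-N^{-1-2/a}\,G\,\mathcal H=0,\qquad
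\Db\big(vN^{-2/q}\big)=N^{-1-2/q}\,F\,\mathcal H=0.
$$
Thus $\tP,\tQ$ are holomorphic where $N>0$. Moreover
\begin{equation}
\label{eq:inverse}
N^{-1}=q|\tP|^a+a|\tQ|^q,\qquad v=\overline{\tQ}\,N^{2/q},\qquad w=\overline{\tP}\,N^{2/a}.
\end{equation}
By the similarity principle applied to $(v,w)$, the zeros of $N$ are isolated and $N^{-1}$ grows at
most like a power near each of them. Therefore $\tP,\tQ$ are meromorphic. The behavior of $v,w$
under $\theta\mapsto\theta+2\pi$ shows that
$$
\tP=e^{-h\zeta}P(e^\zeta)~,\qquad\tQ=e^{h\zeta}Q(e^\zeta)
$$
with $P,Q$ meromorphic on $\C\setminus\{0\}$. Then (\ref{eq:inverse}) is (\ref{eq:rep}).

Now let $\tP,\tQ$ be any holomorphic functions without common zeros, and define $N,v,w$ by
(\ref{eq:inverse}). Put $\mathcal W=q\tP\tQ'-a\tQ\tP'$. From
$$
\D(N^{-1})=aq\big(|\tP|^{a-2}\tP\,\overline{\tP'}+|\tQ|^{q-2}\tQ\,\overline{\tQ'}\big)
$$
we compute
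$$
\D v=2\,\overline{\mathcal W}\,F~,\qquad \D w=-2\,\overline{\mathcal W}\,G~.
$$
So (\ref{eq:lift}) is equivalent to $\mathcal W=1/2$, which is (\ref{eq:W}). For the converse, notice
that (\ref{eq:W}) excludes common zeros. At the poles of $\tP,\tQ$ the functions $v,w$ tend to zero,
so these points are removable.
\QED

\subsection{Proof of Theorem \ref{T:class}}

Take a solution, and let $P,Q$ be given by Lemma \ref{L:mero}. By (\ref{eq:omega}), the poles of
$\omega$ in $Z$ are simple. Let $m_P,m_Q\in\Z$ be the orders of $P,Q$ at one of them. The first
expression for $\omega$ gives $m_P+m_Q=1$. By the second one, the weight is
\begin{equation}
\label{eq:interior}
\frac{qm_Q-am_P}{a+q}=m_Q-\frac2q~.
\end{equation}
In particular its modulus is at least $d_*$.

\medskip
\noindent
{\bf The energy as a flux.} We introduce on $Z$ the functions
$$
R=\log\frac{a|g|^q}{q|k|^a}~,\qquad z=\frac{e^R}{1+e^R}~.
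$$
By (\ref{eq:rep}) we have $dR={\rm Re}\,\omega$. Thus $R$ is harmonic outside the poles of $\omega$,
it diverges at the poles, and $|\nabla R|=|2PQ|^{-1}$. Since $q|\tP|^aN=1-z$ and $a|\tQ|^qN=z$, we find
\begin{equation}
\label{eq:N}
N=4\,q^{-2/a}a^{-2/q}\,z^{2/q}(1-z)^{2/a}\,|\nabla R|^2.
\end{equation}
Hence $|k|^a=N(1-z)/q=\rho(R)|\nabla R|^2$, where $\rho$ is a positive continuous function.
As $dR=dz/(z(1-z))$, we have
\begin{equation}
\label{eq:rho}
\int_\R\rho(R)\,dR=\frac4q\,q^{-2/a}a^{-2/q}\int_0^1z^{\frac2q-1}(1-z)^{\frac2a}\,dz=\frac{\kappa}{2\pi(a+q)}~.
\end{equation}

Let $\sigma$ be the image of the measure $|\nabla R|^2ds\,d\theta$ under $R$. It is locally finite on
$\R$, because $\int\rho\,d\sigma=\mathcal E<\infty$. Take $\eta\in C^\infty_c(\R)$, and a cut-off
function $\chi\in C^\infty_c(\R)$ equal to $1$ near $0$. Put $\chi_\eps=\chi(\eps s)$. Since $R$ is
harmonic on the support of $\eta(R)$,
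$$
\int_Z\eta'(R)|\nabla R|^2\chi_\eps=-\int_Z\eta(R)\,\nabla R\cdot\nabla\chi_\eps~.
$$
The right hand side tends to $0$ as $\eps\to0$, because $\eta(R)\nabla R\in L^2(Z)$ and
$\|\nabla\chi_\eps\|_2\to0$. Thus $\int\eta'\,d\sigma=0$, that is, $\sigma=\Phi\,dR$ for some constant
$\Phi$. By (\ref{eq:rho}),
\begin{equation}
\label{eq:flux}
\mathcal E=\frac{\kappa\,\Phi}{2\pi(a+q)}~.
\end{equation}

\medskip
\noindent
{\bf Rationality.} Near a simple pole with real residue $\lambda$ there is a holomorphic coordinate
$y$ such that $R=\lambda\log|y|$. A small disc around the pole contributes the measure
$2\pi|\lambda|\,dR$ to $\sigma$, on a half-line. Since $\Phi<\infty$ and $|\lambda|\ge(a+q)d_*$, there
are finitely many poles in $Z$.

So $\omega$ is holomorphic in a punctured neighborhood of $x=0$. Its residue $\lambda_0$ at $0$ is
real, since ${\rm Re}\,\omega$ is exact. Put $c=\lambda_0$ if $\lambda_0\neq0$, and $c=1$ otherwise.
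The function $Y=\exp(c^{-1}\!\int\omega)$ is single valued and holomorphic in the punctured
neighborhood, and $\log|Y|-R/c$ is constant. As $\sigma$ is locally finite, $|Y'|^2$ is integrable
on $\{1<|Y|<2\}$. By the area formula, almost every value in this annulus is taken finitely many
times. By Picard's theorem, $0$ is not an essential singularity of $Y$. Hence $\omega=c\,dY/Y$ has at
most a simple pole at $0$. The same argument applies at $x=\infty$.

We have proved that $\omega$, and thus $PQ$, is rational. Also $e^{R}$ grows at most like a power at
$0$ and at $\infty$. The identity
$$
|Q|^{a+q}=\frac qa\,e^R\,|x|^{-(a+q)h}\,|PQ|^a
$$
shows that $Q$ is rational, and then so is $P$.

For $t$ large, the set $\{R<-t\}$ is the union of small discs around the poles with positive residue
on the sphere. Therefore $\Phi$ is $2\pi$ times the sum of the positive residues, and
(\ref{eq:flux}) gives the formula for the energy.

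Finally, let $P,Q$ be rational and satisfy (\ref{eq:W}). Formula (\ref{eq:N}) still holds. Near each
pole of $\omega$ it shows that $N\,ds\,d\theta$ has a density $O(|y|^{\delta-2})$, with $\delta>0$.
Hence $N=q|k|^a+a|g|^q$ is integrable, and $(g,k)$ is a solution by Lemma \ref{L:mero}.
\QED

For $j\in\Z$ and $\ell=h-j$, the functions $P=c_2x^j$, $Q=c_1x^{-j}$ satisfy (\ref{eq:W}) if
$2(a+q)\ell c_1c_2=1$. They give solutions of energy $\kappa|\ell|$, with
\begin{equation}
\label{eq:model}
g=c\,e^{ij\theta}\,e^{(a-1)\ell s}\big(1+\mu e^{(a+q)\ell s}\big)^{-2/q}.
\end{equation}

\begin{Corollary}
\label{C:least}
Every solution has energy at least $\kappa\min\{d,d_*\}$. If equality holds, then $d\le d_*$, and
$\omega$ has no zeros and exactly two poles, with weights $\pm d$. If in addition $d<d_*$, then $g$
is given by (\ref{eq:model}) with $|\ell|=d$.
\end{Corollary}

\proof
Let $m_P,m_Q$ be the orders of $P,Q$ at $x=0$. If $0$ is a pole of $\omega$, then $m_P+m_Q=0$ and the
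weight is $m_Q+h$. Similarly, the weight of a pole at $\infty$ belongs to $\Z-h$. So poles at $0$ and
$\infty$ have weights of modulus at least $d$. All other poles have weights of modulus at least
$d_*$, by (\ref{eq:interior}).

A nonzero rational differential has two more poles than zeros, and its residues add up to zero.
Theorem \ref{T:class} gives the lower bound. It also shows that in case of equality $\omega$ has no
zeros and exactly two poles, with weights $\pm\min\{d,d_*\}$.

Assume equality and $d>d_*$. Then $0$ is neither a pole nor a zero of $\omega$. By (\ref{eq:omega})
this means that $m_P+m_Q=-1$ and $qm_Q-am_P+(a+q)h=0$. Thus $m_Q+h=-2/q$ and $d=d_*$, a contradiction.

If $d<d_*$, then the poles are $0$ and $\infty$. Hence $\omega=(a+q)\ell\,dx/x$ with $|\ell|=d$, and
$PQ$ is constant. From (\ref{eq:omega}) we obtain $Q=c_1x^{\ell-h}$, and the conclusion follows.
\QED

\section{First order inequalities}
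\label{S:first}

\subsection{Proof of Theorem \ref{T:main}}

The case $d=0$ was settled in Section \ref{S:EF}, so let $d>0$. By Lemma \ref{L:compact} in the
Appendix, there is a solution of energy at most $E(h)$, either to (\ref{eq:system}) or to the same
system with $h$ replaced by $2/a$. Since ${\rm dist}(2/a,\Z)=d_*$, Corollary \ref{C:least} gives in
both cases
$$
E(h)\ge\kappa\min\{d,d_*\}.
$$

Lemma \ref{L:EL} and the solutions (\ref{eq:model}) show that $E(h)\le\kappa d$. For $\alpha=0$ we have
$h=2/a$, and hence $K(0)\le(\kappa d_*)^{p/2}$. Testing (\ref{eq:first}) with
$\psi(\eps^{-1}(x-1))$ and letting $\eps\to0$, we get $K(\alpha)\le K(0)$ for any $\alpha$. The value
of $K(\alpha)$ follows.

If $d\le d_*$, then (\ref{eq:model}) with $|\ell|=d$ is a minimizer. The remaining statements follow
from Lemma \ref{L:EL} and Corollary \ref{C:least}, because (\ref{eq:EF}) transforms (\ref{eq:model})
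into (\ref{eq:extremals}).
\QED

\subsection{Proof of Theorem \ref{T:Cauchy}}

For $f\in L^p$ we have $\mathcal Cf\in L^q$ and $D\,\mathcal Cf=2f$. For $\psi\in C^1_c(\C)$ we have
$2\psi=\mathcal C(D\psi)$. So the value of the norm is given by Theorem \ref{T:main}.

Let $h=2/a$ and take a solution of energy $\kappa d_*$. Put $A=P$ and $B=xQ$. Formulas (\ref{eq:EF}),
(\ref{eq:rep}) and (\ref{eq:omega}) become
$$
\psi=\overline B\,\big(q|A|^a+a|B|^q\big)^{-2/q},\qquad
\omega=\frac{dx}{2AB}=q\,\frac{dB}B-a\,\frac{dA}A~,
$$
and (\ref{eq:W}) reads $qAB'-aBA'=1/2$. By Corollary \ref{C:least}, $\omega$ has no zeros and has two
poles, with residues $\pm(a+q)d_*=\pm\min\{a,q\}$.

Let $m_A,m_B$ be the orders of $A,B$ at a point of $\C$. If the point is not a pole, then $m_A+m_B=0$
and $qm_B=am_A$, so both orders vanish. At a pole we have $m_A+m_B=1$ and
$|qm_B-am_A|=\min\{a,q\}$. Then either $(m_A,m_B)=(0,1)$ and $q\le a$, or $(m_A,m_B)=(1,0)$ and
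$a\le q$. In the first case the residue is positive, in the second one it is negative, so each case
occurs at most once.

Therefore $A,B$ are polynomials of degree at most one. If $p<4/3$, that is, $q<a$, then $A$ is
constant and $B$ is not. If $p>4/3$, then $B$ is constant and $A$ is not. If $p=4/3$, then $A,B$ are
linearly independent. Conversely, for any such pair $qAB'-aBA'$ is a nonzero constant. If it is
normalized to be $1/2$, then Theorem \ref{T:class} gives a solution of energy $\kappa d_*$. The
multiples of the corresponding functions $\psi$ are those listed in the statement.
\QED

\begin{Remark}
\label{R:Dirac}
The planar Dirac operator maps $\Psi=(\psi_1,\psi_2)$ to a vector $f$ whose components have moduli
$|D\psi_1|$ and $|D\bar\psi_2|$. Since $p<2<q$, Minkowski's inequality and Theorem \ref{T:Cauchy} give
$$
\kappa d_*\|\Psi\|_q^2\le\kappa d_*\big(\|\psi_1\|_q^2+\|\psi_2\|_q^2\big)
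\le\|D\psi_1\|_p^2+\|D\bar\psi_2\|_p^2\le\|f\|_p^2.
$$
The constant is sharp, as one sees by taking $\psi_2=0$.
\end{Remark}

\section{Second order inequalities}
\label{S:second}

\subsection{Proof of Theorem \ref{T:plane}}

Taking $\psi=\partial_1u-i\partial_2u$ in (\ref{eq:first}) we get
$K(\alpha)\le S(\alpha)\le S_{\rm r}(\alpha)$. If $u$ is radial, then (\ref{eq:EF}) gives $g=r^{1-h}u'(r)$,
where $r=e^s$. In this way we obtain all real functions $g\in C^1_c(\R)$ with $\int e^{hs}g\,ds=0$.
They are dense in $W^{1,p}(\R)$, since this linear functional is unbounded there.

Hence $S_{\rm r}(\alpha)^{2/p}$ is the infimum of the quotient defining $E(h)$ over real functions
independent of $\theta$. By rescaling $s$, this infimum is proportional to $|h|$. It equals
$\kappa|h|$ for small $|h|$, by Theorem \ref{T:main}. Thus $S_{\rm r}(\alpha)=(\kappa|h|)^{p/2}$.

The assumption in $i)$ means that $0<|h|\le d_*$. Then $d=|h|$ and $K(\alpha)=S_{\rm r}(\alpha)$. In
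particular, (\ref{eq:second}) extends to all functions for which both integrals are finite, and
equality holds exactly when $\psi$ is an extremal for (\ref{eq:first}). If $|h|<d_*$, then $\psi$ is
given by (\ref{eq:extremals}) with $j=0$. Since $D\psi=\Delta u$ is real, so is $c$, and $u$ is radial.

Let $p\le4/3$. Then $d_*=2/a$, and $|h|\le d_*$ means $0\le\alpha\le4(p-1)$. If $|h|>d_*$, we concentrate
a test function at a point different from the origin, and we find
$$
S(\alpha)\le S(0)=(\kappa d_*)^{p/2}<S_{\rm r}(\alpha).
$$

Finally, if $\alpha=0$, then the extremals correspond to those functions $\psi$ in Theorem
\ref{T:Cauchy} for which $D\psi$ is real. For $p<4/3$ this means that $c$ is real. For $p=4/3$ we have
$$
D\psi=2\,\overline{(AB'-BA')}\,|A|^2A\,\big(|A|^4+|B|^4\big)^{-3/2},
$$
which can be real only if $A$ is constant. In both cases $\nabla u$ is a real multiple of
$(x-x_0)(1+\mu|x-x_0|^q)^{-2/q}$.
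\QED

\subsection{Proof of Theorem \ref{T:breaking}}
\label{SS:breaking}

Here $n\ge2$ is arbitrary, and the assumption reads $q>\frac{3n}{n-1}$. For $\alpha=0$ the quotient in
(\ref{eq:second}) is translation invariant, so all functions in $C^2_c(\R^n)$ are admissible.

If $u$ is radial and $u'(r)=r^{-n/q}g(\log r)$, then $\Delta u=r^{-n/p}(g'+\frac n{p'}g)$. By
\cite[Theorem 3.5]{Mu}, which is a form of Bliss' inequality \cite{Bl}, the infimum of
$\|g'+\frac n{p'}g\|_p/\|g\|_q$ over $W^{1,p}(\R)$ is achieved by the function that corresponds to
(\ref{eq:U}). The density argument used above shows that the quotient at $U$ equals $S_{\rm r}(0)$. It
also shows that $U$ is a limit of admissible radial functions, for both $\|\Delta\cdot\|_p$ and
$\|\nabla\cdot\|_q$. We have
$$
\Delta U=-n(1+r^q)^{-n/p},\qquad \|\Delta U\|_p^p=\Lambda\|\nabla U\|_q^q,\qquad\Lambda=\frac{n^pq}{p'}~.
$$

Let $s=\log r$, and denote by a dot the derivative with respect to $s$. Given
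$\eta\in C^\infty_c(\R)$, let $y$ be its primitive that vanishes at $+\infty$. Put
$\varphi=y\,\partial_1U\in C^2_c(\R^n)$. The two integrals in (\ref{eq:second}), evaluated at
$U+\eps\varphi$, are $C^2$ functions of $\eps$ near $0$, because $\Delta U<0$ and $q>2$. Their first
derivatives vanish at $0$, as $\varphi$ is odd in $x_1$. Therefore it suffices to find $\eta$ such that
$$
(p-1)\int_{\R^n}|\Delta U|^{p-2}|\Delta\varphi|^2\,dx
-\Lambda\int_{\R^n}|\nabla U|^{q-2}\big(|\nabla\varphi|^2+(q-2)|\partial_r\varphi|^2\big)\,dx<0.
$$

We put
$$
z=\frac{r^q}{1+r^q}~,\qquad\tau=z(1-z)~,\qquad W=r^{n-2}(1+r^q)^{2-n},\qquad M=n(n+q).
$$
Then $\dot z=q\tau$ and
\begin{align*}
\Delta\varphi&=-x_1r^{-2}(1+r^q)^{-n/q}\big(\ddot y+n(1-2z)\dot y-M\tau y\big),\\
\partial_r\varphi&=-x_1r^{-1}(1+r^q)^{-n/q}\big(\dot y+(1-nz)y\big).
\end{align*}
After integration over spheres, the quadratic form above is a positive multiple of
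\begin{multline*}
\mathcal F=\int_\R W\Big\{\big(\ddot y+n(1-2z)\dot y-M\tau y\big)^2\\
-M\tau\Big[(q-1)\big(\dot y+(1-nz)y\big)^2+(n-1)y^2\Big]\Big\}\,ds.
\end{multline*}
The derivative of $W\tau$ is $(n-2+q-nqz)W\tau$. Adding to the integrand the derivative of
$MW\tau\,(2y\dot y+(1-nz)y^2)$, which vanishes at $\pm\infty$, we cancel all terms that contain $y$
undifferentiated. We are left with
$$
\mathcal F=\int_\R W\Big\{\big(\dot\eta+n(1-2z)\eta\big)^2-M(q-3)\,\tau\eta^2\Big\}\,ds.
$$
The substitution $\eta=\tau^{-n/q}\xi(z)$ gives
$$
\mathcal F=\frac1q\int_0^1z^{-b_0}(1-z)^{-b_1}\Big\{q^2z(1-z)|\xi'|^2-M(q-3)\,\xi^2\Big\}\,dz,
$$
where $b_0=\frac{n+2}q$, $b_1=\frac{3n-2}q-(n-2)$ and $\xi\in C^\infty_c(0,1)$ is arbitrary.

If $b_1>0$ we take $\xi=z^{b_0}(1-z)^{b_1}$ and $\lambda=b_0+b_1$. If $b_1\le0$ we take $\xi=z^{b_0}$ and
$\lambda=b_0(1-b_1)$. In both cases
$$
-\big(z^{1-b_0}(1-z)^{1-b_1}\xi'\big)'=\lambda\,z^{-b_0}(1-z)^{-b_1}\xi.
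$$
Moreover, $\xi$ can be approximated in the norm of the form by functions in $C^\infty_c(0,1)$; if $b_1=0$
one uses a logarithmic cut-off at $z=1$. Hence $\mathcal F$ takes negative values as soon as
$M(q-3)>q^2\lambda$. The proof is completed by the identities
$$
M(q-3)-q^2\lambda=
\begin{cases}
\big((n-1)q-3n\big)(2q+n)&\textrm{if $b_1>0$,}\\
(q-2)(nq-2n+2)&\textrm{if $b_1\le0$.}
\end{cases}
$$
\QED

\begin{Remark}
If $p\le\frac{3n}{n+2}$, then $b_1>0$, and the positive function $\xi$ above is the ground state of the
Sturm-Liouville problem. Thus $\mathcal F\ge0$, and $\frac{3n}{n+2}$ is the exact stability threshold of
$U$ with respect to these perturbations.
\end{Remark}

\appendix
\section{Appendix}

We collect here the regularity and compactness results for (\ref{eq:system}). We always assume
$h\notin\Z$. The first proof is a standard regularity lifting, see for instance \cite{CL}.

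\begin{Lemma}
\label{L:regularity}
Solutions to (\ref{eq:system}) are of class $C^2$.
\end{Lemma}

\proof
Put $V=|k|^{a-2}\in L^{q/2}$ and $W=|g|^{q-2}\in L^{a/2}$, so that $g=T(V\bar k)$ and $k=T^t(W\bar g)$.
Fix $0<\eps<\min\{1/a,1/q\}$, and define $r,t$ by $1/r=1/a-\eps$ and $1/t=1/q-\eps$. Write
$V=V_1+V_2$, where $V_2$ is the restriction of $V$ to $\{\delta\le V\le1/\delta\}$, and split $W$ in the
same way.

We have $2/q+1/r=1/2+1/t$ and $2/a+1/t=1/2+1/r$. By Lemma \ref{L:linear} and by the H\"older and Sobolev
inequalities, for $\delta$ small the real linear map
$$
(g_1,k_1)\mapsto\big(T(V_1\bar k_1),\,T^t(W_1\bar g_1)\big)
$$
is a contraction both on $L^q\times L^a$ and on $L^t\times L^r$. The functions $V_2\bar k$ and $W_2\bar g$
are bounded and vanish outside sets of finite measure. So $(T(V_2\bar k),T^t(W_2\bar g))$ belongs to both
spaces, and the Neumann series shows that $(g,k)\in L^t\times L^r$.

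Letting $\eps$ increase, we see that one of $g,k$ belongs to all Lebesgue spaces with large finite
exponent. By Lemma \ref{L:linear}, first the other function and then both belong to $W^{1,r}$ for all
large $r$. The nonlinearities are of class $C^{1,\gamma}_{\rm loc}$ for some $\gamma>0$, because $a,q>2$.
Schauder estimates conclude the proof.
\QED

\begin{Lemma}
\label{L:compact}
There exists a solution of energy at most $E(h)$, either to (\ref{eq:system}) or to the same system with
$h$ replaced by $2/a$.
\end{Lemma}

\proof
Write $E=E(h)$. Choose $f_\nu$ such that $\|f_\nu\|_p^p=E$ and that $g_\nu=Tf_\nu$ satisfies
$\|g_\nu\|_q^q\to E$. Put $k_\nu=T^t(|g_\nu|^{q-2}\bar g_\nu)$. Then $\|k_\nu\|_a^a\le E$ and
$\int k_\nu f_\nu=\|g_\nu\|_q^q\to E$. So H\"older's inequality is asymptotically an equality, and the
uniform convexity of $L^p$ gives
\begin{equation}
\label{eq:PS}
f_\nu-|k_\nu|^{a-2}\bar k_\nu\to0\quad\textrm{in $L^p(Z)$.}
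\end{equation}

To exclude vanishing we use Hedberg's argument \cite{He}. Let $\mathcal M$ be the maximal operator on $Z$,
and let
$$
m(f)=\sup_{\zeta\in Z,~0<r\le1}~r^{-2/a}\int_{B_r(\zeta)}|f|.
$$
The kernel bound in Lemma \ref{L:linear} and a dyadic decomposition yield
$$
|Tf|\le C\mathcal Mf~,\qquad |Tf|\le C\big(r\,\mathcal Mf+r^{-2/q}m(f)\big)\quad\textrm{for $0<r\le1$.}
$$
Optimizing in $r$ we get $|Tf|\le C(\mathcal Mf)^{p/q}m(f)^{p/2}$. Therefore
$\|Tf\|_q\le C\|f\|_p^{p/q}m(f)^{p/2}$, and $m(f_\nu)$ is bounded away from zero. After translations in $Z$
and up to a subsequence, there are radii $r_\nu\to r_\infty\in[0,1]$ such that
\begin{equation}
\label{eq:nonzero}
r_\nu^{-2/a}\int_{B_{r_\nu}(0)}|f_\nu|\ge c>0.
\end{equation}

The sequence $(g_\nu,k_\nu)$ is bounded in $W^{1,p}\times W^{1,q'}$ and in $L^q\times L^a$. If $r_\infty>0$,
we can assume that it converges almost everywhere to a pair $(g,k)$. Then the nonlinear terms converge in
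$L^1_{\rm loc}$. By (\ref{eq:PS}) and (\ref{eq:nonzero}), $(g,k)$ solves (\ref{eq:system}) and $k\neq0$. Its
energy is at most $E$ by Fatou's lemma.

If $r_\infty=0$, we apply the same argument to $r_\nu^{2/q}g_\nu(r_\nu x)$ and $r_\nu^{2/a}k_\nu(r_\nu x)$. This
rescaling preserves the norms of the functions in $L^q$, $L^a$ and the norms of their gradients in $L^p$,
$L^{q'}$. It replaces $h$ by $r_\nu h$. In the limit we obtain $(\psi,\phi)\in L^q(\C)\times L^a(\C)$ such that
$$
D\psi=|\phi|^{a-2}\bar\phi~,\qquad -D\phi=|\psi|^{q-2}\bar\psi~,\qquad0<\|\phi\|_a^a\le E.
$$
Then $g=x|x|^{-2/a}\psi$ and $k=|x|^{2/a}\phi$ solve (\ref{eq:system}) with $h=2/a$, and the energy is
$\|\phi\|_a^a$.
\QED

\begin{thebibliography}{99}
\footnotesize

\bibitem{Am} B. Ammann, The smallest Dirac eigenvalue in a spin-conformal class and cmc immersions,
{\em Comm. Anal. Geom.} {\bf 17} (2009), 429--479.

\bibitem{Au} T. Aubin, Probl\`emes isop\'erim\'etriques et espaces de Sobolev,
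{\em J. Differential Geom.} {\bf 11} (1976), 573--598.

\bibitem{Bl} G.A. Bliss, An integral inequality, {\em J. London Math. Soc.} {\bf 5} (1930), 40--46.

\bibitem{CM} P. Caldiroli, R. Musina, Rellich inequalities with weights,
{\em Calc. Var. Partial Differential Equations} {\bf 45} (2012), 147--164.

\bibitem{CL} W. Chen, C. Li, {\em Methods on Nonlinear Elliptic Equations}, AIMS, 2010.

\bibitem{CW} K.S. Chou, T.Y.H. Wan, Asymptotic radial symmetry for solutions of $\Delta u+e^u=0$ in a
punctured disc, {\em Pacific J. Math.} {\bf 163} (1994), 269--276.

\bibitem{DEL} J. Dolbeault, M.J. Esteban, M. Loss, Rigidity versus symmetry breaking via nonlinear flows
on cylinders and Euclidean spaces, {\em Invent. Math.} {\bf 206} (2016), 397--440.

\bibitem{FLZ} S. Fan, G.-D. Li, J. Zhang, Symmetry and symmetry breaking for the general-$p$
Caffarelli-Kohn-Nirenberg inequality, arXiv:2611.38792.

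\bibitem{FL} R.L. Frank, M. Loss, Which magnetic fields support a zero mode?,
{\em J. Reine Angew. Math.} {\bf 788} (2022), 1--36.

\bibitem{Fr} T. Friedrich, On the spinor representation of surfaces in Euclidean 3-space,
{\em J. Geom. Phys.} {\bf 28} (1998), 143--157.

\bibitem{He} L.I. Hedberg, On certain convolution inequalities,
{\em Proc. Amer. Math. Soc.} {\bf 36} (1972), 505--510.

\bibitem{Lie} E.H. Lieb, Sharp constants in the Hardy-Littlewood-Sobolev and related inequalities,
{\em Ann. of Math.} {\bf 118} (1983), 349--374.

\bibitem{MS} D. McDuff, D. Salamon, {\em $J$-holomorphic Curves and Symplectic Topology}, 2nd ed.,
Amer. Math. Soc., 2012.

\bibitem{MSS} G. Metafune, M. Sobajima, C. Spina, Weighted Calder\'on-Zygmund and Rellich inequalities in
$L^p$, {\em Math. Ann.} {\bf 361} (2015), 313--366.

\bibitem{Mu} R. Musina, Weighted Sobolev spaces of radially symmetric functions, arXiv:1206.6957.

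\bibitem{Ta} G. Talenti, Best constant in Sobolev inequality,
{\em Ann. Mat. Pura Appl.} {\bf 110} (1976), 353--372.

\bibitem{Ta2} G. Talenti, Elliptic equations and rearrangements,
{\em Ann. Scuola Norm. Sup. Pisa Cl. Sci.} {\bf 3} (1976), 697--718.

\bibitem{WZ} G. Wang, M. Zhang, Stability of spinorial Sobolev inequalities on $\mathbb S^n$, preprint (2025).

\end{thebibliography}

\end{document}
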